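\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}

\begin{document}
\title{A local limit theorem for the number of zeros of random trigonometric polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, atom by atom, the asymptotic law of the number $N_n$ of real zeros of a random trigonometric polynomial of degree $n$. The coefficients are i.i.d., centered and have an exponential moment. They may be discrete, for instance random signs. We prove that $\P(N_n=2k)$ is given by a Gaussian density up to an error $n^{-1+\eps}$. This yields the central limit theorem, with a rate $n^{-1/2+\eps}$ whose exponent $1/2$ is optimal. It also shows that the law of $N_n$ is close in total variation to that of the Gaussian model exactly when the fourth moment of the coefficients is $3$. The main tool is an arithmetic description of the sparse exponential sums that stay close to the integers.
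\end{abstract}
\maketitle

\section{Introduction}

The study of the real zeros of random trigonometric polynomials goes back to Dunnage \cite{Du}, who found their mean number for Gaussian coefficients. Granville and Wigman \cite{GW} computed the variance and proved a central limit theorem in the Gaussian case, and Aza\"{\i}s and Le\'on \cite{AL} gave another proof. Recently Huang, Su and Wang \cite{HSW} obtained the Wasserstein rate $(\log n)^2/\sqrt n$, again for Gaussian coefficients.

We consider the polynomials
\begin{equation}\label{pol}
X_n(t)=\frac1{\sqrt n}\sum_{k=1}^n\big(a_k\cos kt+b_k\sin kt\big)
\end{equation}
with i.i.d. coefficients of a general law, and the number $N_n$ of their zeros in a period. On a window of length $O(1/n)$, the number of zeros converges in law to that of the Gaussian process with sinc covariance \cite{IKM}. Coutin and Peralta \cite{CP} asked how fast this happens, and proved the rate $n^{-\alpha}$ for every $\alpha<1/24$. On the whole period, the mean is universal \cite{Fl} and $N_n$ is exponentially concentrated under suitable tail assumptions \cite{NZ}. The variance is linear in $n$, with a constant that depends on the fourth moment. This was discovered by Bally, Caramellino and Poly \cite{BCP} and extended to discrete laws by Do, Nguyen and Nguyen \cite{DNN}. We know of no central limit theorem in the literature for \eqref{pol} with non-Gaussian coefficients. For Weyl polynomials, one was proved very recently by Aguirre and Nguyen \cite{AN}.

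Here we take the question of \cite{CP} to the whole period and to the finest scale, that of the individual probabilities. Theorem \ref{main} states that, with $\sigma_n^2=\Var N_n$,
\[
\P(N_n=2k)=\frac{2}{\sqrt{2\pi}\,\sigma_n}\exp\Big(-\frac{(2k-2n/\sqrt3)^2}{2\sigma_n^2}\Big)+O(n^{-1+\eps}).
\]
In particular $N_n$ obeys no hidden congruence beyond its parity, even when the coefficients are $\pm1$.

The difficulty is to show that $\E e^{i\theta N_n/2}$ is small for $\theta$ of order one. Random signs admit no small perturbation: heuristically, changing one sign creates or destroys about $\sqrt n$ pairs of zeros all around the circle. We proceed in three steps.
\begin{enumerate}
\item We decouple along patterns of coefficients chosen so that, at each point of the circle, one of them is very small. This leaves a function of fewer than $\sqrt n$ short arcs at a time.
\item We show that the characteristic function of the coefficients can be large at such a sparse frequency only because of roots of unity.
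\item We deduce that adding a Gaussian noise of variance $t$ changes the relevant expectation almost polynomially in $t$. For $t>0$ the noise makes the expectation small, and we extrapolate to $t=0$.
\end{enumerate}

Several ingredients are borrowed. Decoupling by Cauchy--Schwarz is used as in \cite{CTV} and in the local limit theorems of Berkowitz \cite{Be} and Sah and Sawhney \cite{SS}. Small polynomials with coefficients $0,\pm1$ come from the pigeonhole principle, as in Borwein and Erd\'elyi \cite{BE}. Diophantine bounds for the characteristic function at a bounded number of points are due to Konyagin and Schlag \cite{KS} and to \cite{DNN}; we need them at almost $\sqrt n$ points, and use Dobrowolski's theorem \cite{Do} with a gap argument in the manner of Lenstra \cite{Le}. For small $\theta$ we use Chatterjee's theorem \cite{Ch} and a differential equation in the style of Tikhomirov \cite{Ti}.

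Section \ref{s2} states the results. Section \ref{s3} treats sums of local functionals of $X_n$. Section \ref{s4} splits the error into three terms and estimates them, and Section \ref{s5} concludes. The appendices contain the arithmetic statement, the construction of the patterns, and the use of Stein's method.

\section{Framework and main results}\label{s2}

\subsection{Random trigonometric polynomials}
Let $N_n$ be the number of zeros of $X_n$ in $[0,2\pi)$, counted with multiplicity, with $N_n=0$ if $X_n\equiv0$. It is an even integer.

\begin{hyp}\label{H}
The variables $a_k,b_k$, $k\ge1$, are i.i.d., with mean $0$, variance $1$, and $\E e^{c|a_1|}<\infty$ for some $c>0$.
\end{hyp}

Put $\mu_n=2n/\sqrt3$ and $\sigma_n^2=\Var N_n$. Under Hypothesis \ref{H}, the main theorem of \cite{DNN} gives
\begin{equation}\label{var}
\frac{\sigma_n^2}n\longrightarrow V:=c_G+\frac2{15}\big(\E a_1^4-3\big),\qquad c_G\approx0.558 .
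\end{equation}
Thus $V\ge c_G-4/15>0$. For Gaussian coefficients, Rice's formula gives $\E N_n=2\sqrt{(n+1)(2n+1)/6}=\mu_n+O(1)$.

\subsection{Main results}
Let $\varphi$ be the standard normal density and $Z$ a standard normal variable.

\begin{theorem}\label{main}
Assume Hypothesis \ref{H} and let $\eps>0$. For all large $n$,
\[
\sup_{k\in\mathbb Z}\Big|\P(N_n=2k)-\frac2{\sigma_n}\varphi\Big(\frac{2k-\mu_n}{\sigma_n}\Big)\Big|\le n^{-1+\eps}.
\]
\end{theorem}

\begin{corollary}\label{cor}
Assume Hypothesis \ref{H} and let $\eps>0$. For all large $n$, the following hold.
\begin{enumerate}
\item[(i)] $\sum_k\big|\P(N_n=2k)-\frac2{\sigma_n}\varphi\big(\frac{2k-\mu_n}{\sigma_n}\big)\big|\le n^{-1/2+\eps}$.
\item[(ii)] $cn^{-1/2}\le\sup_y\big|\P(N_n\le\mu_n+y\sigma_n)-\P(Z\le y)\big|\le n^{-1/2+\eps}$, with $c>0$.
\item[(iii)] $|\P(N_n/2\equiv j\bmod q)-1/q|\le n^{-1/2+\eps}$ for all integers $j$ and $q\ge1$.
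\end{enumerate}
Moreover, if $N_n^G$ is the number of zeros for Gaussian coefficients, then
\[
d_{TV}(N_n,N_n^G)\longrightarrow d_{TV}\big(\sqrt V\,Z,\sqrt{c_G}\,Z\big),
\]
and this limit vanishes if and only if $\E a_1^4=3$.
\end{corollary}

\begin{remark}
No smoothness or symmetry of the law is assumed. We do not remove the factor $n^\eps$, and we have not tried to weaken the moment assumption.
\end{remark}

\subsection{Conventions}
Throughout, $n$ is large and $\ell=\log n$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. Conditioning on $|a_k|,|b_k|\le\ell^2$ changes the law of $N_n$, and the first four moments of the coefficients, by negligible amounts. We assume this bound from now on. The symbol $\E^G$ denotes expectation with standard Gaussian coefficients.

We use an integer parameter $\Lambda=n^{o(1)}$ that is larger than every power of $\ell$. We write $A\lesssim B$ for $A\le\Lambda^CB$, with $C$ a constant. The constants $C$ in exponents $n^{C\eps}$ are absolute.

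Let $F$ be a $C^2$ function of independent variables with values in $[-M,M]$, $M\ge1$. If $|\nabla F|^2+\sum_k\|\partial_k^2F\|_\infty^2\le v$ everywhere, then
\begin{equation}\label{conc}
\|F-\E F\|_s\le CM^2\sqrt{sv},\qquad s\ge2.
\end{equation}
Indeed, the squared oscillations of $F$ in the single coordinates add up to at most $CM^4v$ at every point, so \cite[Theorem 6.7]{BLM} applies to $\pm F$.

\section{Local functionals of trigonometric polynomials}\label{s3}

\subsection{Local spaces}
We give $\mathbb C^n$ the real inner product $\langle u,v\rangle=\operatorname{Re}\sum u(k)\overline{v(k)}$. Put $e_t(k)=n^{-1/2}e^{ikt}$ and $f_v(t)=\langle v,e_t\rangle$. Then $X_n=f_\xi$ with $\xi(k)=a_k+ib_k$. In this section we also allow $\xi(k)$ to be replaced by $0$ for $k\le n_0$, where $0\le n_0\le n_1:=\lfloor n/\Lambda\rfloor$.

Let $\X=\{2\pi j/n:0\le j<n\}$. The \emph{cell} of $x\in\X$ is $x+[-\pi,\pi)/n$. Distances are taken on the circle, and a set is \emph{separated} if its points are at distance at least $\Lambda^2/n$ from each other. Given a degree $d\le\Lambda^{1/10}$, let
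\[
V_x=\{k\mapsto P(k/n)e^{ikx}:P\in\mathbb C[y],\ \deg P\le d\},
\]
and let $\Pi_x$ be the orthogonal projection onto $V_x$. Markov's inequality for polynomials gives
\begin{equation}\label{markov}
\sup_{[0,1]}|P|^2\le Cd^2|v|^2/n\qquad\text{for }v(k)=P(k/n)e^{ikx}.
\end{equation}
With Parseval's identity on $\X$, it follows that for every coordinate vector $e$ and every $v\in\mathbb C^n$,
\begin{equation}\label{frame}
|\Pi_xe|^2\lesssim1/n,\qquad\sum_{x\in\X}|\Pi_xv|^2\lesssim|v|^2 .
\end{equation}

Fix an orthonormal basis of $V_x$, and let $\T_x$ be the torus obtained by reducing the coordinates modulo $2n^2$. A function on the centered fundamental cube is viewed as a periodic function on $V_x$. Fix an even Schwartz probability density $\chi$ whose Fourier transform $\hat\chi$ is supported in $[-1,1]$. Let $\zeta_x\in V_x$ be independent vectors, independent of $\xi$, whose coordinates are $n^{-40}$ times independent variables of density $\chi$. Then $|\zeta_x|\le n^{-39}$ except with negligible probability. Our local variables are
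\[
Y_x=\Pi_x\xi+z_x+\zeta_x ,
\]
where the shifts $z_x\in V_x$ are deterministic. \emph{All estimates of this section are uniform in the shifts.}

We use two windows $w_0,w_1:\mathbb Z\to[0,1]$, supported in $[6n_1,n-6n_1]$. The first equals $1$ on $[n/3,2n/3]$ and the second on $[8n_1,n-8n_1]$. Convolving indicator functions with $\lceil\ell^2\rceil$ boxes, we arrange that for $j\le\ell^2$ their $j$th differences are bounded by $(C\ell^2/n)^j$ and $(C\ell^2/n_1)^j$ respectively. Let $Q$ be a polynomial of degree at most $2d$, bounded by $1$ on $[0,1]$. Summation by parts shows that
\begin{equation}\label{decay}
\sum_kw(k)Q(k/n)e^{ikt}\ \text{ is negligible if }|t|\ge\Lambda^2/n,
\end{equation}
for $w=w_0,w_1,w_0^2,w_1^2$. For $w=w_0$ and $d=\lceil\ell^2\rceil$, the condition $|t|\ge\ell^6/n$ suffices.

\subsection{Frequencies}
Let $\Phi(h)=\E e^{i\langle h,\xi\rangle}$. Let $S\subset\X$ have at most $J$ points, and let $\Psi$ be a bounded function on $\prod_{x\in S}\T_x$. Averaging over the $\zeta_x$ turns $\Psi$ into a trigonometric polynomial, so
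\begin{equation}\label{fourier}
\E\Psi\big((Y_x)_{x\in S}\big)=\sum_\omega c_\omega\Phi(h),\qquad h=\sum_{x\in S}\omega_x,\qquad\sum_\omega|c_\omega|\le e^{J\sqrt\Lambda}\|\Psi\|_\infty .
\end{equation}
Here $\omega=(\omega_x)$ runs over the frequencies of $\Psi$ with $\omega_x\in V_x$ and $|\omega_x|\le n^{41}$. We put $K=J\Lambda$ and call $\omega$ \emph{visible} if $|\Phi(h)|\ge e^{-K}$. The other frequencies contribute at most $e^{-K/2}\|\Psi\|_\infty$ to \eqref{fourier}.

A point $x\in\X$ is \emph{$L$-generic} if $\dist(qx/2\pi,\mathbb Z)\ge L\Lambda^3/n$ for all integers $1\le q\le L\ell$. At most $3L^2\ell\Lambda^3$ points fail to be so. Let $\mathcal S$ be the set of points that are not $\ell^3$-generic. Then $|\mathcal S|\lesssim1$.

The following proposition is proved in Appendix \ref{apA}.

\begin{proposition}\label{arith}
Assume that $K\le\sqrt n\Lambda^{-10}$ and that $\omega$ is visible. Let $L=2K$. If $S$ lies in an arc of length $\ell^{-3}$, one may take $L=\ell^3$ instead.
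\begin{enumerate}
\item[(i)] Let $W$ be a separated set of $L$-generic points, $w\in\{w_0,w_1\}$, and $v_x\in V_x$ unit vectors. Then $\sum_{x\in W}\langle h,wv_x\rangle^2\le CK$.
\item[(ii)] We have $\sum|\omega_x|^2\le CK$, where the sum is over the $L$-generic $x\in S$ at distance at least $\Lambda^2/n$ from the rest of $S$.
\end{enumerate}
\end{proposition}

\subsection{Concentration and universality}
Fix a smooth even $\vartheta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $R\ge1$ define $\kappa_R$ by
\[
\hat\kappa_R(y)=\hat\chi(y/R\Lambda)+\big(1-\hat\chi(y/R\Lambda)\big)\vartheta(y/R).
\]
Then $\hat\kappa_R=1$ on $[-R,R]$ and $\hat\kappa_R=0$ outside $[-R\Lambda,R\Lambda]$. Also $\|\kappa_R\|_1\le1+C\Lambda^{-2}$ and $|\kappa_R(s)|\le CR\Lambda(1+R|s|)^{-3}$. Let $\K_R$ denote the product of these kernels over the coordinates of $V_x$, and also the convolution by it. Its $L^1$ norm is at most $2$. For a function $\psi$ on $\T_x$ put
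\[
[\psi]=\max_{R\in\{\Lambda,\Lambda^2\}}\big\|\,|\K_R|*|\psi|\,\big\|_\infty .
\]
If $x\notin\mathcal S$, Proposition \ref{arith}(ii) with $J=1$ shows that $\psi-\K_\Lambda\psi$ has no visible frequency. Hence
\begin{equation}\label{one}
|\E\psi(Y_x)|\le[\psi]+Ce^{-\Lambda/2}\|\psi\|_\infty,\qquad x\notin\mathcal S.
\end{equation}

Call $\psi$ \emph{tame} if $|\psi|\lesssim1$ and its variation along each unit segment is $\lesssim1$. Moving one coordinate at a time, we get for tame $\psi$
\begin{equation}\label{tame}
[\psi(\cdot+p)-\psi]\lesssim|p|,\qquad\text{and hence}\qquad[\psi-\K_R\psi]\lesssim1/R .
\end{equation}

\begin{proposition}\label{mom}
Let $\psi_x$, $x\in\X$, satisfy $|\psi_x|\lesssim1$ and $[\psi_x]\lesssim\alpha\le1$. For $2\le s\le\sqrt n\Lambda^{-12}$,
\[
\Big\|\sum_x\psi_x(Y_x)-\E^G\sum_x\psi_x(Y_x)\Big\|_s\lesssim\sqrt{s\alpha n}+s .
\]
\end{proposition}

\begin{proof}
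We may take $s$ even. Write $\psi_x^\flat=\K_{\Lambda^2}\psi_x$ and $\psi^\sharp_x=\psi_x-\psi_x^\flat$.

\textbf{Step 1.} We show that $\|\sum\psi_x^\sharp(Y_x)\|_s\lesssim\sqrt{s\alpha n}+s$. The points of $\mathcal S$ contribute $\lesssim1$. The other points split into $\lesssim1$ classes, each separated and contained in an arc of length $\ell^{-3}$. It suffices to treat one class.

Expand the $s$th power into monomials $\prod_{x\in S}(\psi^\sharp_x)^{m_x}$, and apply to each of them the identity
\[
1=\sum_{B\subset S}\ \prod_{x\in B}(1-\K_\Lambda)\prod_{x\in S\setminus B}\K_\Lambda ,
\]
where each operator acts on the variable of index $x$. The frequencies of the term $B$ satisfy $|\omega_x|>\Lambda$ on $B$. By Proposition \ref{arith}(ii) with $J=s$, none of them is visible if $|B|>Cs/\Lambda$. All such terms together contribute at most $n^s\Lambda^{Cs}e^{-s\Lambda/2}\le1$.

Consider the other terms. If $x\notin B$ and $m_x=1$, the term vanishes, because $\K_\Lambda\psi_x^\sharp=0$. If $x\notin B$ and $m_x\ge2$, the factor of index $x$ is at most $\Lambda^{Cm_x}\alpha$. There are at most $n^{Cs/\Lambda}\le2^s$ choices for $B$, and $S\setminus B$ has $j\le s/2$ points. The $s$th moment is therefore at most
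\[
1+\Lambda^{Cs}s^s\sum_{j\le s/2}\frac{(\alpha n)^j}{j!}\le\Lambda^{C's}s^s\max(1,\alpha n/s)^{s/2}.
\]
This step also applies to Gaussian coefficients, so $|\E^G\sum\psi^\sharp_x(Y_x)|\lesssim\sqrt{\alpha n}+1$.

\textbf{Step 2.} By Bernstein's inequality, $\psi^\flat_x$ and its first three derivatives are $\lesssim\alpha$. By Hoeffding's inequality in the $\zeta_x$, the sum $\sum\psi_x^\flat(Y_x)$ differs from its average $F(\xi)$ over the $\zeta_x$ by $\lesssim\alpha\sqrt{sn}$ in $L^s$. By \eqref{frame}, $|\nabla F|^2\lesssim\alpha^2n$ and $|\partial_k^2F|\lesssim\alpha$. So \eqref{conc} gives $\|F-\E F\|_s\lesssim\alpha\sqrt{sn}$. Finally $|\partial_k^3F|\lesssim\alpha n^{-1/2}$, and Lindeberg's replacement gives $|\E F-\E^GF|\lesssim\alpha\sqrt n$.
\end{proof}

\section{Rate of convergence of the law of the number of zeros}\label{s4}

Fix a small $\eps>0$ and put $\Gamma=(\log\log n)^2$. The next lemma is proved in Appendix \ref{apB}.

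\begin{lemma}\label{pattern}
There are $r\asymp\Gamma/\sqrt{\log\Gamma}$ nonzero polynomials $q_1,\dots,q_r$, with coefficients in $\{-1,0,1\}$ and degree at most $\sqrt\ell$, such that $\min_j|q_j(e^{it})|\le e^{-\Gamma}$ for every real $t$.
\end{lemma}

From now on $\Lambda=2^r$. This is larger than every power of $\ell$, and $\Lambda=e^{o(\Gamma)}$. Unless stated otherwise, $d=\lceil\ell^2\rceil$, $n_0=0$ and the shifts are zero.

For $v\in V_x$, let $T_v(s)$ be the Taylor polynomial of degree $d$ of $s\mapsto f_v(x+s/n)$. The vectors $\xi$ and $\Pi_x\xi$ give the same Taylor polynomial. On the cell it is negligibly close to $X_n(x+s/n)$ in $C^3$. For $v$ in the fundamental cube, let $N_x(v)$ be the number of distinct zeros of $T_v$ in $[-\pi,\pi)$. Let $U_x(v)$ be the number of those at which $T_v'>0$. Both are $0$ if $T_v\equiv0$. Along a line in the cube they are at most $d$ and change value $O(d)$ times, so they are tame. Put
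\[
\tilde N=\sum_xN_x(Y_x),\qquad\tilde U=\sum_xU_x(Y_x).
\]

Call a function $F$ on $[-\pi,\pi]$ \emph{unstable} if $|F|+|F'|\le n^{-20}$ somewhere, or if $|F|\le n^{-20}$ at an endpoint. If $F$ is not unstable, its zeros are simple, and their number and directions survive any perturbation of size $n^{-30}$ in $C^1$. Let $\mathcal B$ be the event that $T_{Y_x}$ is unstable for some $x\in\mathcal S$.

\begin{lemma}\label{reg}
We have $\P(\mathcal B)\lesssim n^{-1/2}$. Outside an event of probability at most $n^{-10}$:
\begin{enumerate}
\item[(i)] no $T_{Y_x}$ with $x\notin\mathcal S$ is unstable;
\item[(ii)] $|N_n-\tilde N|+|N_n-2\tilde U|\lesssim1$;
\item[(iii)] $N_n=\tilde N=2\tilde U$ unless $\mathcal B$ occurs.
\end{enumerate}
In particular $\|N_n-\tilde N\|_2\lesssim1$.
\end{lemma}

\begin{proof}
The linear forms $v\mapsto T_v(s)$ and $v\mapsto T_v'(s)$ are almost orthogonal and have norms of order $1$. So one of their $2\times2$ minors in the coordinates of $V_x$ is $\gtrsim1$. Integrating first in these two coordinates, we see that the indicator $\psi$ of $\{|T_v(s)|,|T_v'(s)|\le\delta\}$ has $[\psi]\lesssim\delta^2$. Similarly, that of $\{|T_v(s)|\le\delta\}$ has $[\psi]\lesssim\delta$. On the cube, $|T_v'|,|T_v''|\le n^3$. A grid of mesh $n^{-23}$ and \eqref{one} show that $T_{Y_x}$ is unstable with probability $\lesssim n^{-17}$ for $x\notin\mathcal S$. This gives (i), and (iii) follows.

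Each cell of $\mathcal S$ is at distance $\lesssim1/n$ from an endpoint of a stable cell, where $|X_n|\ge n^{-21}$. Since $|X_n(t)|\le ne^{n|\operatorname{Im}t|}$, Jensen's formula shows that the cell contains $\lesssim1$ zeros. Along a run of stable cells, upcrossings and downcrossings alternate. This gives (ii).

Finally, $|\Phi(h)|\le e^{-c|h|^2}$ when all coordinates of $h$ are at most $c$. By Esseen's inequality, for every $t$, the pair $(X_n(t),X_n'(t)/n)$ lies in a given disc of radius $Cn^{-1/2}$ with probability $O(1/n)$. Likewise $\P(|X_n(t)|\le n^{-1/2})=O(n^{-1/2})$. Except with negligible probability, $|X_n'|/n+|X_n''|/n^2\le\ell^4$ everywhere. A grid of mesh $n^{-1/2}\ell^{-4}$ in each cell of $\mathcal S$ gives the bound on $\P(\mathcal B)$.
\end{proof}

Let $\theta_0=n^{-1/2+2\eps}$. By Fourier inversion,
\begin{equation}\label{split}
\P(N_n=2k)-\frac2{\sigma_n}\varphi\Big(\frac{2k-\mu_n}{\sigma_n}\Big)=I_1+I_2+I_3,
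\end{equation}
where
\begin{align*}
I_1&=\P(N_n=2k)-\P(\tilde U=k),\\
I_2&=\frac1{2\pi}\int_{|\theta|\le\theta_0}e^{-ik\theta}\,\E e^{i\theta\tilde U}d\theta-\frac2{\sigma_n}\varphi\Big(\frac{2k-\mu_n}{\sigma_n}\Big),\\
I_3&=\frac1{2\pi}\int_{\theta_0<|\theta|\le\pi}e^{-ik\theta}\,\E e^{i\theta\tilde U}d\theta .
\end{align*}

\subsection{Estimation of $I_3$}

\begin{proposition}\label{high}
Let $H$ be a function of $(Y_x)_{x\in\mathcal S}$ with $|H|\le1$. Then $\E[He^{i\theta\tilde U}]$ is negligible, uniformly in $H$ and in $\theta_0\le|\theta|\le\pi$. In particular $I_3$ is negligible.
\end{proposition}

\begin{proof}
Put
\[
m=\big\lceil\max(\Lambda^4,n^{2\eps-1}\theta^{-4})\big\rceil,\qquad\eta=\sqrt{m/n},\qquad\lambda=\theta^2\eta n .
\]
Either $\eta\lesssim n^{-1/2}$ or $\lambda\le2n^\eps$. In both cases,
\begin{equation}\label{param}
n^\eps\le\lambda\lesssim\sqrt n,\qquad\eta\le2n^{-3\eps},\qquad\eta\sqrt\lambda\le n^{-2\eps}.
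\end{equation}

\medskip
\textbf{Step 1: decoupling.} Let $n_0=\lfloor n^{1-\eps}\rfloor$ and $\rho=e^{-\ell^{1/3}}$. The law of $a_1$ is not degenerate. So there are intervals $A_+,A_-$ of length $\rho$, each of probability at least $c\rho$, whose centers differ by $2\beta$ with $c\le\beta\le C$.

Cut $[1,n_0]$ into blocks of $\lfloor\sqrt\ell\rfloor+1$ consecutive indices, and give them the types $1,\dots,r$ cyclically. Consider a block of type $j$ starting at $k$. Let $\nu^+$ be the law of its $a$'s conditioned on $a_{k+l}\in A_\pm$ whenever the $l$th coefficient of $q_j$ is $\pm1$. Define $\nu^-$ in the same way from $-q_j$. The law of the block dominates $n^{-o(1)}(\nu^++\nu^-)/2$. Hence we may generate the blocks so that each of them, independently and with probability $n^{-o(1)}$, is \emph{free}. This means that it is chosen by a fair sign between a sample of $\nu^+$ and a sample of $\nu^-$ that agree where the coefficients of $q_j$ vanish.

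Except with negligible probability there are $m$ free blocks of each type. We condition on everything in $[1,n_0]$ but the signs $\varsigma_{ji}$ of these blocks, $j\le r$, $i\le m$. The part of the coefficient vector with indices in $[1,n_0]$ is then
\[
z=z_0+\sum_{j,i}\varsigma_{ji}q^{ji}.
\]
Here $q^{ji}$ is supported in its block, which starts at $k_{ji}$. There it equals $\beta$ times the coefficient vector of $q_j$, up to $O(\rho)$ in each entry. Hoeffding's inequality, applied to $z$ and to $z-z_0$, allows us to assume that $\sup|f_{z_0}|\lesssim n^{-\eps/2}$. In the rest of the proof, $\xi$ is the remaining part of the coefficient vector, and $z_x=\Pi_xz$.

Let $\varsigma'$ be an independent copy of $\varsigma$, and put
\[
p_j=\sum_i(\varsigma'_{ji}-\varsigma_{ji})q^{ji},\qquad p_I=\sum_{j\in I}p_j,\qquad D_x(v)=\sum_{I\subset\{1,\dots,r\}}(-1)^{|I|}U_x(v+\Pi_xp_I).
\]
Write $D=\sum_xD_x(Y_x)$. Apply the Cauchy--Schwarz inequality to each of the $r$ groups of signs, with $\xi$ and the $\zeta_x$ fixed, and then Jensen's inequality. This gives
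\begin{equation}\label{CS}
\big|\E[He^{i\theta\tilde U}]\big|^{\Lambda}\le\E_{\varsigma,\varsigma'}\big|\E_{\xi,\zeta}[H^*e^{i\theta D}]\big| .
\end{equation}
Here $H^*$ is a product of translates of $H$ and $\overline H$. It depends on the same cells as $H$, and $|H^*|\le1$.

Put $\varrho=e^{-\ell^{1/4}}$ and $\eta'=\eta\varrho^2$. We claim that, with probability at least $1-e^{-\Lambda^2}$, the pair $(\varsigma,\varsigma')$ satisfies:
\begin{enumerate}
\item[(P1)] $\max_j|\Pi_xp_j|\lesssim\eta$ and $\min_j|\Pi_xp_j|\lesssim\eta e^{-\Gamma}$ for all $x\in\X$;
\item[(P2)] $\sup|f_z|\lesssim n^{-\eps/2}$;
\item[(P3)] $\min_j|f_{p_j}(x)|\ge2\eta'$ for at least $9n/10$ points $x\in\X$.
\end{enumerate}
By \eqref{markov} and Markov's inequality, $|\Pi_xq^{ji}|\lesssim n^{-1/2}(|q_j(e^{ix})|+\rho)$. So (P1) and (P2) follow from Hoeffding's inequality and Lemma \ref{pattern}.

For (P3), fix $j$. Let $\X_j$ be the set of $x\in\X$ with $|q_j(e^{ix})|\ge\varrho$ and $|\sum_le^{2ik_{jl}x}|\le m/2$. The Mahler measure of $q_j$ is at least $1$, so $\{|q_j|<\varrho\}$ has measure $O(\ell^{-1/4}\log\ell)$. This set is a union of $O(\sqrt\ell)$ arcs. With Parseval's identity for the second condition, we get $|\X\setminus\X_j|=o(n/r)$. For $x\in\X_j$,
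\[
S(x):=\frac{f_{p_j}(x)}{\eta|q_j(e^{ix})|}=\frac1{\sqrt m}\sum_l(\varsigma'_{jl}-\varsigma_{jl})\Big(\beta\cos(k_{jl}x+\arg q_j(e^{ix}))+O(\sqrt\rho)\Big).
\]
The squares of these cosines add up to at least $m/4$. By the Berry--Esseen theorem, $G=n^{-1}\sum_{x\in\X_j}\vartheta(r^2S(x))$ has mean $O(r^{-2})$. As a function of the signs, $G$ has gradient $O(r^2(m^{-1/2}+\sqrt\rho))$, by Parseval's identity. Its second derivatives are $O(r^4/m)$. Since $m\ge\Lambda^4$, \eqref{conc} gives $G=O(r^{-2})$ with probability $1-e^{-2\Lambda^2}$. A union bound over $j$ proves (P3).

Fix a pair satisfying (P1)--(P3). By \eqref{CS}, it is enough to prove that
\begin{equation}\label{goal}
|\E[H^*e^{i\theta D}]|\le Ce^{-\Lambda^2}.
\end{equation}

\medskip
\textbf{Step 2: polynomial approximation.} Let $J$ be the even integer nearest to $\lambda e^{-3\Gamma/4}$. We find a polynomial $P$ in the variables $D_x(Y_x)^\pm$, of degree at most $2J$, such that
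\begin{equation}\label{approx}
\E|e^{i\theta D}-P|\le e^{-\sqrt J}
\end{equation}
uniformly under any additional deterministic shifts of the $Y_x$. The sup norms of its monomials will add up to at most $n^{CJ}$.

We have $|D_x|\lesssim1$. By \eqref{tame} and (P1), $[D_x]\lesssim\alpha:=\eta e^{-\Gamma}$. For Gaussian coefficients, $\Pi_x\xi$ has covariance at least $1/2$ on $V_x$, by \eqref{markov}. So $\E^GD_x(Y_x)$ is an $r$th difference of a smooth function, and is at most $d(Cr)^r\prod_j|\Pi_xp_j|\le n^{-2}$. Put $D^\pm=\sum D_x(Y_x)^\pm$ and $D^*=D^++D^-$. Proposition \ref{mom} and \eqref{one} give a constant $C_1$ such that, for $2\le s\le J\ell^2$,
\[
\|D\|_s\le\Lambda^{C_1}(\sqrt{s\alpha n}+s),\qquad\|D^*\|_s\le\Lambda^{C_1}(\alpha n+s).
\]
Note that $\theta^2\alpha n\le2Je^{-\Gamma/4}$. Put $a=\Lambda^{-C_1}/20$.

If $|\theta|\le a$, then $\|\theta D\|_J\le J/10$. The Taylor polynomial of degree $J-1$ of $e^{i\theta D}$ then has mean error at most $(e/10)^J$.

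If $|\theta|>a$, then $\alpha n\le\lambda_0:=Je^{-\Gamma/5}$. Hence $\P(aD^*>y)\le e^{-y}$ for $\lambda_0\le y\le J\ell^2$. The Laguerre polynomials $L_j$ satisfy $|L_j(y)|\le\min(e^{y/2},(1+y)^j)$ for $y\ge0$. Their generating function gives
\[
e^{i\theta y}=(1-u)\sum_{j\ge0}u^jL_j(ay),\qquad u=\frac{-i\theta}{a-i\theta},\qquad|u|^2\le1-\frac{a^2}{11}.
\]
Truncate at degree $J$ the series for $e^{i\theta D^+}$ and $e^{-i\theta D^-}$, and let $P$ be the product. The error is $\lesssim e^{-Ja^2/22}e^{aD^*/2}$, and it is always at most $n^{CJ}$. Its mean is therefore
\[
\lesssim e^{-Ja^2/22+\lambda_0}+n^{CJ}e^{-J\ell^2}.
\]
Since $\lambda_0=o(Ja^2)$, this proves \eqref{approx}.

\medskip
\textbf{Step 3: adding noise.} Let $K=3J\Lambda$, so that $K\le\min(\lambda,\sqrt n\Lambda^{-10})$. At least $n/2$ points of $\X$ are $2K$-generic, satisfy the inequality in (P3), and are at distance more than $\ell^6/n$ from $\mathcal S$. Choose among them a separated set $W$ with $|W|\gtrsim n$.

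For $x\in W$, put $u_x=w_0e_x$ and $B_x=\{y\in\X:|y-x|\le\ell^6/n\}$. Let $\gamma_x$ be independent standard Gaussian variables. Let $g(t)$ be the value of $\E[H^*e^{i\theta D}]$ when $Y_y$ is replaced by $Y_y+\sqrt t\,\gamma_x\Pi_yu_x$ for all $x\in W$ and $y\in B_x$. Define $\tilde g(t)$ in the same way from $H^*P$. By \eqref{approx}, $|g-\tilde g|\le e^{-\sqrt J}$.

Each monomial of $H^*P$ involves at most $3J$ cells. So \eqref{fourier} gives
\[
\tilde g(t)=\sum_\omega c_\omega\Phi(h)e^{-t\varkappa(\omega)/2},\qquad\varkappa(\omega)=\sum_{x\in W}\Big\langle\sum_{y\in B_x}\omega_y,u_x\Big\rangle^2,\qquad\sum|c_\omega|\le e^{K/4}.
\]
By \eqref{decay}, the inner product differs negligibly from $\langle h,u_x\rangle$. By Proposition \ref{arith}(i), there is a constant $C_2$ such that $\varkappa(\omega)\le C_2K$ for visible $\omega$. Put $\tau=1/(C_2K)$. Expanding the exponentials, we see that on $[0,\tau]$ the function $\tilde g$ is within $O(e^{-K/2})$ of a polynomial of degree $K$. By the extremal property of Chebyshev polynomials, the value at $0$ of such a polynomial is at most $C$ times its maximum on $[\tau/K^2,\tau]$. Hence
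\begin{equation}\label{extrap}
|g(0)|\le C\max_{\tau/K^2\le t\le\tau}|g(t)|+Ce^{-\sqrt J}.
\end{equation}

\medskip
\textbf{Step 4: the effect of the noise.} Fix $t\in[\tau/K^2,\tau]$, so that $n^{-4/5}\le\sqrt t\le n^{-\eps/3}$. Since the $\gamma_x$ are independent and do not affect $H^*$,
\begin{equation}\label{prod}
|g(t)|\le\E\prod_{x\in W}\Big|\E_{\gamma_x}\exp\Big(i\theta\sum_{y\in B_x}D_y\Big)\Big| .
\end{equation}
For $x\in W$ let $I(x)=\{j:f_{p_j}(x)<0\}$ and $F_x(s)=f_{\xi+z+p_{I(x)}}(x+s/n)$. Put $s_1=\ell^{-2}$. For $1\le\kappa\le4$, say that a function $F$ on $[-2\ell^6,2\ell^6]$ has property $\mathcal E_\kappa$ if:
\begin{itemize}
\item $\|F\|_{C^3}\le\kappa\ell$, and $F''\ge1/\kappa$ on $[-s_1,s_1]$;
\item $F$ has a critical point $s_0$ with $|s_0|\le\kappa s_1/8$ and $|F(s_0)|\le\kappa\sqrt t/100$;
\item $|F|+|F'|\ge1/(\kappa\Lambda)$ for $|s|\ge s_1$, and $|F|\ge1/(\kappa\Lambda)$ at the odd multiples of $\pi$.
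\end{itemize}
A perturbation of size $n^{-2}$ in $C^3$ turns $\mathcal E_1$ into $\mathcal E_2$, and $\mathcal E_2$ into $\mathcal E_4$.

\emph{(a) One point.} Suppose that $F_x$ has $\mathcal E_4$ and that $|\zeta_y|\le n^{-39}$ on $B_x$. We show that the factor of index $x$ in \eqref{prod} is at most
\begin{equation}\label{gain}
1-c\,\theta^2\min(1,\eta'/\sqrt t).
\end{equation}
For $|\gamma|\le1$ consider the functions $F_{I,\gamma}(s)=f_{\xi+z+p_I+\sqrt t\gamma u_x}(x+s/n)$. They are within $n^{-\eps/4}$ of $F_x$ in $C^2$. So in each cell of $B_x$, their number of upcrossings outside $[-s_1,s_1]$ does not depend on $(I,\gamma)$. On $[-s_1,s_1]$ they are convex and positive at the endpoints. They have one upcrossing there if their minimum $M_I(\gamma)$ is negative, and none if it is positive. The same holds for the polynomials that define the $U_y$, provided that $|M_I(\gamma)|>n^{-2}$.

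The $f_{p_j}$ have degree at most $n_0$. By Bernstein's inequality they vary by $\lesssim\eta n^{-\eps}$ on the cell. So (P3) gives $M_I\ge M_{I(x)}+\eta'$ for $I\ne I(x)$. Therefore
\[
\sum_{y\in B_x}D_y=0\ \text{ if }M_{I(x)}(\gamma)>n^{-2},\qquad\sum_{y\in B_x}D_y=\pm1\ \text{ if }-\eta'/2<M_{I(x)}(\gamma)<-n^{-2}.
\]
On $[-s_1,s_1]$ we have $1/4\le f_{u_x}(x+s/n)\le1$. So $M_{I(x)}$ increases in $\gamma$ at a rate between $\sqrt t/4$ and $\sqrt t$, and $|M_{I(x)}(0)|\le\sqrt t/25$. The first case thus has probability at least $c$, and the second at least $c\min(1,\eta'/\sqrt t)$. Since $|e^{i\theta}-1|\ge2|\theta|/\pi$, we obtain \eqref{gain}.

\emph{(b) The Gaussian probability.} For Gaussian coefficients, $F_x$ has $\mathcal E_1$ with probability $\gtrsim\sqrt t$. Indeed, $F_x$ is a stationary Gaussian process plus a mean that is $o(1)$ in $C^3$. Its covariances are within $O(n^{-\eps})$ of those of the sinc process. By Rice's formula \cite{AW}, the expected number of critical points $s_0$ with $|s_0|\le s_1/8$, $|F_x(s_0)|\le\sqrt t/100$ and $F_x''(s_0)\in[2,3]$ is at least $cs_1\sqrt t$. Under $\mathcal E_1$ there is only one critical point in this interval. It thus suffices to show that, given such values of $(F_x,F_x',F_x'')(s_0)$, the other requirements hold with probability $1-o(1)$.

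The $C^3$ bound does, by Gaussian tail bounds, and it implies the convexity. The Gram determinant of $1,y,y^2,e^{isy},ye^{isy}$ in $L^2[-1,1]$ is analytic in $s$, positive for $s\ne0$, and has a positive limit at infinity. So it is at least $c\min(1,|s|)^C$. Hence $(F_x(s),F_x'(s))$ has conditional density at most $\ell^C$ for $|s|\ge s_1$. A grid of mesh $1/(\ell\Lambda)$ shows that the last requirement fails with probability at most $\ell^C/\Lambda+o(1)$.

\emph{(c) Many points.} We apply Proposition \ref{mom} with the degree $d'=\lceil\ell^7\rceil$, with the shifts given by the projections of $z+p_{I(x)}$, and with new variables $\zeta'_x$. For this degree, Taylor polynomials are negligibly close to $F_x$ on $[-2\ell^6,2\ell^6]$. For $x\in W$, let $\psi_x(v)$ be the indicator that $|v|\le n$ and that $T_v$ has $\mathcal E_2$. For such $v$, the polynomials $T_{v\pm\sqrt te_x}$ have different numbers of zeros in $[-s_1,s_1]$. This number is a tame function, so $[\psi_x]\lesssim\sqrt t$ by \eqref{tame}.

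By (b), the Gaussian mean of $\sum\psi_x$ is $\gtrsim n\sqrt t\ge n^{1/5}$. Proposition \ref{mom} with $s=\Lambda^3$ shows that $\sum\psi_x\gtrsim n\sqrt t$ with probability $1-e^{-\Lambda^2}$. With the same probability, at most $\Lambda^3$ of the $\zeta_y$ and $\zeta_x'$ exceed $n^{-39}$. Then (a) applies to $\gtrsim n\sqrt t$ points, and
\[
|g(t)|\le\exp\big(-\Lambda^{-C}\theta^2n\min(\sqrt t,\eta')\big)+2e^{-\Lambda^2}.
\]
By \eqref{param}, $\theta^2n\eta'=\lambda\varrho^2\ge n^{\eps/2}$ and $\theta^2n\sqrt t\ge c\lambda K^{-3/2}/\eta\ge cn^{2\eps}$. With \eqref{extrap}, this proves \eqref{goal}.
\end{proof}

\subsection{Estimation of $I_2$}
We return to $n_0=0$ and zero shifts.

\begin{proposition}\label{low}
For $|\theta|\le\theta_0$,
\[
\big|\E e^{i\theta\tilde N}-e^{i\theta\mu_n-\theta^2\sigma_n^2/2}\big|\le n^{-1/2+C\eps}.
\]
Consequently $|I_2|\le n^{-1+C\eps}$.
\end{proposition}

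\begin{proof}
Let $R=n^{5\eps}$, let $J$ be the even integer nearest to $R$, and let $K=J\Lambda$. Put $N_x^\flat=\K_RN_x$ and $N_x^\sharp=N_x-N^\flat_x$, both evaluated at $Y_x$. Let $N^\flat$ and $N^\sharp$ be their sums over $x$. Let $\mathcal G$ be the set of $2K$-generic points, so that $|\X\setminus\mathcal G|\le n^{11\eps}$. Write $y\sim x$ if $|x-y|<\Lambda^2/n$.

\textbf{Step 1: distant cells.} The frequencies of $N_x^\sharp$ satisfy $|\omega_x|>R$, and $R^2$ is much larger than $K$. By Proposition \ref{arith}(ii), for $x\in\mathcal G$,
\begin{equation}\label{far}
|\E[N_x^\sharp\Psi]|\lesssim e^{-K/2}\|\Psi\|_\infty
\end{equation}
whenever $\Psi$ depends on fewer than $J$ cells $y\not\sim x$.

For $|s|\le|\theta|$ write $\theta N^\flat+sN^\sharp=\Theta_x+\Theta_x'$, where $\Theta_x$ collects the cells $y\sim x$. Then $|\Theta_x|\lesssim|\theta|$. By Proposition \ref{mom} with $\alpha=1$, a centering of $\Theta_x'$ has $L^J$ norm $\lesssim\theta_0\sqrt{Jn}$, hence at most $J/10$. We may therefore replace the exponential by its Taylor polynomial of degree $J-1$. Then \eqref{far} shows that $\E[N^\sharp_xe^{i\Theta'_x}]$ is negligible for $x\in\mathcal G$.

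\textbf{Step 2: nearby cells.} Put
\[
\mathcal A=\sum_{x\in\mathcal G}\sum_{y\sim x}N_x^\sharp N_y^\flat,\qquad\mathcal A'=\sum_{x\in\mathcal G}\sum_{y\sim x}N^\sharp_xN^\sharp_y,
\]
with means $A$ and $A'$. By \eqref{one} and \eqref{tame}, $|A|+|A'|\lesssim n/R$.

We claim that $\mathcal A$ and $\mathcal A'$ have standard deviation $\lesssim\sqrt n$. Use Section \ref{s3} with the parameter $\Lambda^{40}$ and the degree $\Lambda^3$, and call the new local variables $Y''_x$. For $y\sim x$, each unit vector of $V_y$ is negligibly close to the new space at $x$. So $\Pi_yY_x''=Y_y+O(n^{-38})$ except with negligible probability. By Lemma \ref{reg}(i), replacing $Y_y$ by $\Pi_yY''_x$ in all the terms of index $x$ changes $\mathcal A$ and $\mathcal A'$ by $\lesssim1$ in $L^2$. The claim now follows from Proposition \ref{mom}.

\textbf{Step 3: a differential equation.} Let $g(s)=\E e^{i(\theta N^\flat+sN^\sharp)}$. We have $e^{i(\Theta_x+\Theta'_x)}-e^{i\Theta_x'}=i\Theta_xe^{i(\Theta_x+\Theta_x')}+O(\Theta_x^2)$. By Steps 1 and 2,
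\[
g'(s)=-\E\big[(\theta\mathcal A+s\mathcal A')e^{i(\theta N^\flat+sN^\sharp)}\big]+O(n^{C\eps})=-(\theta A+sA')g(s)+O(n^{C\eps}).
\]
Since $\theta^2(|A|+|A'|)\le1$, we get
\begin{equation}\label{ode}
\E e^{i\theta\tilde N}=e^{-\theta^2(2A+A')/2}\,\E e^{i\theta N^\flat}+O(n^{-1/2+C\eps}).
\end{equation}

\textbf{Step 4: mean and variance.} By Proposition \ref{mom}, $N^\flat$ and $N^\sharp$ have standard deviation $\lesssim\sqrt n$. With \eqref{far} and Lemma \ref{reg}, this gives
\[
\E N^\flat=\E N_n+O(n^{C\eps}),\qquad\Var N^\flat+2A+A'=\sigma_n^2+O(n^{1/2+C\eps}).
\]
In particular $\Var N^\flat\ge cn$, by \eqref{var}. The functions $N_x^\flat$ are even, and their derivatives of order at most $6$ are $O(n^{C\eps})$. Removing the $\zeta_x$ changes $N^\flat$ by $O(n^{-30})$ in $L^2$. So Lemma \ref{stein} applies to $N^\flat$.

Its first assertion, and the formula for $\E N^\flat$ in the Gaussian case, give $\E N^\flat=\mu_n+O(n^{C\eps})$. Its second assertion and \eqref{ode} then give the estimate of the characteristic function.

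Finally $\P(\tilde N\ne2\tilde U)\lesssim n^{-1/2}$ by Lemma \ref{reg}. So $\E e^{i\theta\tilde U}=e^{i\theta\mu_n/2-\theta^2\sigma_n^2/8}+O(n^{-1/2+C\eps})$ for $|\theta|\le\theta_0$. The Gaussian integral over $|\theta|>\theta_0$ is negligible, and the bound on $I_2$ follows.
\end{proof}

\subsection{Estimation of $I_1$}

\begin{lemma}\label{I1}
We have $|I_1|\lesssim n^{-1+2\eps}$.
\end{lemma}

\begin{proof}
By Lemma \ref{reg}, $|I_1|\le n^{-10}+\sum_{|j|\le\Lambda^C}\P(\mathcal B,\ \tilde U=k+j)$. Apply Fourier inversion and Proposition \ref{high} with $H=\mathbf 1_{\mathcal B}$. Each term of the sum is at most $\theta_0\P(\mathcal B)$ plus a negligible quantity, and $\P(\mathcal B)\lesssim n^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{s5}

By Lemma \ref{I1} and Propositions \ref{low} and \ref{high}, the right side of \eqref{split} is at most $n^{-1+C\eps}$, uniformly in $k$. Since $C$ is absolute and $\eps$ is arbitrarily small, Theorem \ref{main} follows.

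Let $\pi_k=\frac2{\sigma_n}\varphi(\frac{2k-\mu_n}{\sigma_n})$. This sequence is unimodal, and its maximum has order $n^{-1/2}$. So its sums over half-lines and over residue classes are within $O(n^{-1/2})$ of the corresponding Gaussian integrals. Sum the estimate of Theorem \ref{main} over $|2k-\mu_n|\le n^{1/2+\eps}$. The $\pi_k$ in this range add up to $1+O(n^{-1/2})$, so the law of $N_n$ gives mass $O(n^{-1/2+2\eps})$ to the complement. After renaming $\eps$, this proves (i), (iii) and the upper bound in (ii). The lower bound holds because $N_n$ has an atom of order $n^{-1/2}$.

For the last assertion, apply (i) to both models. Then use \eqref{var} and a Riemann sum. \qed

\appendix
\section{Sparse exponential sums close to the integers}\label{apA}

We prove Proposition \ref{arith}. If $a'$ is an independent copy of $a_1$, then
\[
1-|\E e^{iua_1}|^2\ge8\,\E\dist\big(u(a_1-a')/2\pi,\mathbb Z\big)^2 .
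\]
So $|\Phi(h)|\ge e^{-K}$ implies that, for some real $\beta$ with $c\le|\beta|\le C$,
\[
\beta h(k)=y(k)+\rho(k),\qquad\sum_{n_1<k\le n}|\rho(k)|^2\le CK,
\]
where $y(k)$ is a Gaussian integer nearest to $\beta h(k)$. Put $\delta=CK/\sqrt{n_1}$ with $C$ large. Then $n^{-1/2}\le\delta\le\Lambda^{-9}$.

Let $p_1,\dots,p_K\in[0,n_1]$ be integers and $\varsigma\in\{\pm1\}^K$. The functions $k\mapsto\sum_l\varsigma_lh(k+p_l)$ on $[1,n-n_1]$ are bounded by $n^{43}$. They lie in a space of real dimension at most $2J(d+1)$. Hence the vectors $\varsigma$ fall into at most $e^{K/100}$ \emph{classes}, within each of which these functions agree up to $1/n$.

\medskip
\textbf{Step 1: $|\rho(k_0)|\le4\delta$ for every $k_0\in[3n_1,n-n_1]$.} Choose the $p_l$ independently and uniformly in $[0,n_1]$, and the signs at random. Put $Z_i=\sum_{l\ne i}\varsigma_l\rho(k_0+p_l-p_i)$. Then $\E|Z_i|^2\le\delta^2$. So we can fix the $p_l$ in such a way that $\sum_i|Z_i|^2\le2K\delta^2$ for at least half of the vectors $\varsigma$.

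Some class contains more of these vectors than a Hamming ball of radius $K/4$ can hold. It thus contains two of them, $\varsigma$ and $\varsigma'$, that differ in at least $K/4$ places. At one such place $i$ we have $|Z_i|^2+|Z_i'|^2\le16\delta^2$. Evaluating at $k=k_0-p_i$ gives
\[
\pm\rho(k_0)+\tfrac12(Z_i-Z_i')\in\mathbb Z[i]+O(1/n).
\]
Since $|\rho(k_0)|=\dist(\rho(k_0),\mathbb Z[i])$, the claim follows.

\medskip
\textbf{Step 2: a linear recurrence.} Take $K$ intervals $A_l\subset[0,n_1]$, each of $\Delta=\lfloor n_1/2K\rfloor$ integers, with gaps of the same length. Note that $\Delta\ge K\Lambda^{18}$. Choose $p_l$ uniformly in $A_l$, and the signs at random. For $k\in A:=[3n_1,n-2n_1]$, the sum $\sum_l\varsigma_l\rho(k+p_l)$ has independent centered terms. They are bounded by $4\delta$ and have total variance $O(\delta^2)$. By Bernstein's inequality, with probability $1-1/n$ the sum is at most $1/4$ for all $k\in A$.

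Put $v_p=(y(k+p))_{k\in A}$, viewed as a vector over $\mathbb Q$. On the event above, the integer vector $\sum\varsigma_lv_{p_l}$ is determined by the class of $\varsigma$. So for a proportion $1-2/n$ of the choices of $(p_l)$, this random vector has an atom of mass at least $\frac12e^{-K/100}$. Such an atom has two consequences. First, $v_{p_1},\dots,v_{p_K}$ have rank less than $K/4$, since $j$ independent vectors force all atoms to be at most $2^{-j}$. Second, there is a nonzero polynomial
\[
Q(z)=\sum_lc_lz^{p_l},\qquad c_l\in\{-1,0,1\},\qquad\sum_lc_lv_{p_l}=0 .
\]

Suppose that every subspace of dimension less than $K/4$ contains at most a quarter of the $v_p$, $p\in A_l$, for every $l$. Then each new vector $v_{p_l}$ raises the rank with probability at least $3/4$, until the rank reaches $K/4$. This contradicts the first consequence. So some such subspace contains more than a quarter of the $v_p$, $p\in A_l$, for some $l$. It then contains more than $K/4$ among some $2K$ consecutive $v_p$, which are therefore linearly dependent.

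Thus $y$ agrees on $[5n_1,n-2n_1]$ with a two-sided linear recurrent sequence. Let $g\in\mathbb Q[z]$ be the minimal polynomial of this sequence. Then $\deg g<2K$ and $g(0)\ne0$. The relation $Q$ annihilates the sequence at more than $2K$ consecutive places, hence everywhere. So $g$ divides $Q$.

\medskip
\textbf{Step 3: the roots of $g$ are roots of unity.} Let $\alpha$ be a root of $g$. As a root of $Q$, it is an algebraic integer. The exponents of $Q$ differ by at least $\Delta$. So each conjugate of $\alpha$ has modulus at most $K^{1/\Delta}$, and the Mahler measure satisfies
\[
\log M(\alpha)\le2K\log K/\Delta\le\Lambda^{-17}.
\]
Dobrowolski's theorem \cite{Do} implies that $\log M(\alpha)\ge c/\log^3(2+\deg\alpha)$ for every nonzero algebraic integer that is not a root of unity. Hence $\alpha$ is a root of unity.

\medskip
\textbf{Step 4: short arcs.} Suppose that $S$ lies in an arc of length $\ell^{-3}$ centered at $x_0$. For $k\in A$, the entire function $j\mapsto h(k+j)e^{-ijx_0}$ is bounded by $n^{43}$ on $|j|\le2\ell^3$. On $|j|\le\ell^3$ it is therefore within $n^{-20}$ of a polynomial in $j/\ell^3$, of degree at most $100\ell$, with coefficients bounded by $n^{43}$. By the pigeonhole principle there are $c_j\in\{-1,0,1\}$, $0\le j\le\ell^3$, not all zero, such that
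\[
\Big|\sum_jc_je^{ijx_0}(j/\ell^3)^\nu\Big|\le n^{-50}\qquad\text{for all }\nu\le100\ell .
\]
Then $|\sum_jc_jh(k+j)|\le1/n$. By Step 1, $\sum_jc_jy(k+j)=0$ on $A$. Hence $\deg g\le\ell^3$. In all cases, $\deg g\le L$.

\medskip
\textbf{Step 5: conclusion.} Let $x$ be $L$-generic, and let $e^{i\tau_j}$ be the roots of $g$, repeated according to multiplicity. Let $\mu_q$ be the multiplicity of the $q$th cyclotomic polynomial in $g$. This polynomial has degree at least $q/\ell$ when $\mu_q>0$, so $\sum q\mu_q\le L\ell$. Genericity gives
\[
|x-\tau_j|\ge\frac{\Lambda^3}{\ell n},\qquad\sum_j\frac1{|x-\tau_j|}\le C\sum_qq\mu_q\Big(\frac n{L\Lambda^3}+\ell\Big)\le\frac{C\ell n}{\Lambda^3}.
\]
Let $u=wv_x$ and $\hat u(t)=\sum_k\overline{u(k)}e^{ikt}$. With $d_j=\lceil20/|x-\tau_j|\rceil$, put
\[
\Psi(t)=\hat u(t)\prod_j\bigg[1-\Big(\frac{\sin(d_j(t-\tau_j)/2)}{d_j\sin((t-\tau_j)/2)}\Big)^{2\lceil\ell^2\rceil}\bigg].
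\]
The product takes values in $[0,1]$. It is negligibly close to $1$ for $|t-x|\le\Lambda^2/n$, since each ratio is at most $1/3$ there. Elsewhere $\hat u$ is negligible, by \eqref{decay}. So $\Psi-\hat u$ is negligible.

The product has degree at most $C\ell^3n/\Lambda^3<n_1$. So $\Psi=\sum\Psi_ke^{ikt}$ is a polynomial with exponents in $[5n_1,n-5n_1]$. It is divisible by $g$, and hence $\sum y(k)\Psi_k=0$. It follows that $\beta\langle h,u\rangle-\langle\rho,u\rangle$ is negligible. By \eqref{decay}, the vectors $wv_x$, $x\in W$, are orthogonal up to negligible errors. Bessel's inequality now gives (i).

For (ii), take $w=w_1$ and $v_x=\omega_x/|\omega_x|$. By \eqref{markov}, $\langle\omega_x,w_1v_x\rangle\ge|\omega_x|/2$. By \eqref{decay}, the other $\omega_y$ contribute negligibly to $\langle h,w_1v_x\rangle$. So (ii) follows from (i). \qed

\section{Small polynomials with coefficients $0,\pm1$}\label{apB}

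We prove Lemma \ref{pattern}. Let $M=\lceil\Gamma^3\rceil$, and let $c_0>0$ be a small constant.

\medskip
\textbf{Step 1.} Let $E$ be a union of at most $k$ arcs, of total length at most $c_0/\Gamma$, where $kM\le e^\Gamma$. We claim that some nonzero polynomial, with coefficients $0,\pm1$ and degree less than $kM$, is at most $e^{-2\Gamma}$ on $E$.

Cover $E$ by at most $2c_0kM/\Gamma^2$ arcs of length $\Gamma/(kM)$. On each of them, a polynomial with coefficients $0,1$ and degree less than $kM$ is within $e^{-4\Gamma}$ of its Taylor polynomial of degree $\lceil20\Gamma\rceil$. In the variable scaled by the length of the arc, the Taylor coefficients are at most $e^{2\Gamma}$. Rounding all of them to precision $e^{-3\Gamma}$ leaves at most $e^{Cc_0kM}<2^{kM}$ possibilities. Two polynomials therefore have the same rounded data, and their difference proves the claim.

\medskip
\textbf{Step 2.} Let $\nu=\lceil\log\Gamma\rceil$ and $\gamma=\nu^{-1/2}$. Cover $[0,2\pi\gamma]$ by $\asymp\gamma\Gamma$ arcs of length at most $c_0/\Gamma$. Let $g_i$ be the polynomials given by Step 1 for these arcs, with $k=1$, and put
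\[
q_i(z)=\prod_{0\le a<\nu}g_i(z^{M^a}).
\]
These polynomials have coefficients $0,\pm1$, by uniqueness of expansions in base $M$. If $M^at$ lies in $[0,2\pi\gamma]$ modulo $2\pi$ for some $a<\nu$, then $\min_i|q_i(e^{it})|\le M^\nu e^{-2\Gamma}\le e^{-\Gamma}$.

For any other $t$, the first $\nu$ digits of $t/2\pi$ in base $M$ all exceed $\gamma M-1$. These $t$ lie in at most $M^\nu$ arcs of length $2\pi M^{-\nu}$, whose total length is at most $2\pi e^{-\gamma\nu/2}$. Split these arcs into $O(1+\Gamma e^{-\sqrt\nu/2})=o(\gamma\Gamma)$ groups, each of total length at most $c_0/\Gamma$. Apply Step 1 to each group, with $k=M^\nu$.

In all we have used $\asymp\gamma\Gamma$ polynomials. Their degrees are at most $M^{\nu+1}=e^{O(\log^2\Gamma)}\le\sqrt\ell$. \qed

\section{Stein's method for the smooth part}\label{apC}

\begin{lemma}\label{stein}
Let $G_x$ be even functions on $V_x$ whose derivatives of order at most $6$ are $O(n^{C\eps})$, and let $F=\sum_xG_x(\Pi_x\xi)$. Then $\E F=\E^GF+O(n^{C\eps})$. If $\Var F\ge cn$, then also
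\[
\big|\E e^{i\theta F}-e^{i\theta\E F-\theta^2\Var F/2}\big|\le|\theta|n^{C\eps}.
\]
\end{lemma}

\begin{proof}
We view $\xi$ as a vector of $2n$ real coordinates. The letter $S$ denotes any quantity $O(n^{C\eps})$. By \eqref{frame}, everywhere and in operator norm,
\begin{equation}\label{der}
|\nabla F|\le S\sqrt n,\qquad\|\nabla^2F\|\le S,\qquad\|\nabla^2\partial_jF\|\le S/\sqrt n,\qquad|\partial_j^2\partial_l^2F|\le S/n .
\end{equation}
The odd derivatives of $G_x$ have Gaussian mean zero. By Lindeberg's replacement, those of orders $1$ and $3$ have mean at most $S/\sqrt n$. This remains true if some coordinates of $\xi$ are made Gaussian and one is set to zero. Hence $|\E\partial_jF|\le S$ and $|\E\partial_j^3F|\le S/n$ for all these hybrid vectors. A replacement to fourth order now gives $|\E F-\E^GF|\le S$.

Let $\xi'$ be an independent copy of $\xi$. Let $\xi^A$ be $\xi$ with the coordinates in $A$ replaced by those of $\xi'$, and let $\Delta_jF(\xi)=F(\xi)-F(\xi^{\{j\}})$. Put
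\[
T_A=\sum_{j\notin A}\Delta_jF(\xi)\Delta_jF(\xi^A),\qquad T=\frac12\sum_{|A|<2n}\frac{T_A}{\binom{2n}{|A|}(2n-|A|)} .
\]
By \cite[Theorem 2.2]{Ch}, the Wasserstein distance between $F$ and the normal law with the same mean and variance is at most
\begin{equation}\label{chat}
\sqrt{\frac{\Var T}{\Var F}}+\frac1{2\Var F}\sum_j\E|\Delta_jF|^3 .
\end{equation}
The weights in $T$ add up to $O(\ell)$.

Put $\delta_j=\xi'_j-\xi_j$ and $t_j=\E\partial_j^2F$. By \eqref{conc} and \eqref{der}, $\|\partial_jF\|_8\le S$ and $\|\partial_j^2F-t_j\|_8\le S/\sqrt n$. Therefore $-\Delta_jF=\delta_j\partial_jF+\frac12t_j\delta_j^2$, up to an error $S/\sqrt n$ in $L^4$. The second term of \eqref{chat} is thus at most $S$. Moreover, $T_A$ is within $S\sqrt n$ in $L^2$ of $\langle u,u^A\rangle$, where
\[
u_j=\big(\delta_j\partial_jF(\xi)+\tfrac12t_j\delta_j^2\big)\mathbf 1_{j\notin A}
\]
and $u^A$ is defined likewise with $\partial_jF(\xi^A)$. Both vectors have norm at most $S\sqrt n$.

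Resample $\xi_l$ or $\xi_l'$. The term $j=l$ of $\langle u,u^A\rangle$ has $L^2$ norm at most $S$. By Taylor's formula and \eqref{der}, the sum of the other terms changes by at most
\[
S\Big|\sum_j\partial_l\partial_jF(\xi)\,\delta_ju^A_j\Big|+S\Big|\sum_j\partial_l\partial_jF(\xi^A)\,\delta_ju_j\Big|
\]
plus a quantity of $L^2$ norm at most $S$. Since $\|\nabla^2F\|\le S$, the squares of these bounds add up over $l$ to at most $Sn$. The Efron--Stein inequality gives $\Var T_A\le Sn$. Hence \eqref{chat} is at most $S$, which proves the lemma.
\end{proof}

\end{document}
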